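\documentclass{amsart}
\usepackage{amsmath, amssymb, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Rc}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\W}{\mathcal{W}}

\begin{document}
\title[A curvature estimate for collapsed Ricci flows]{A local curvature estimate for collapsed solutions to the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the curvature of a complete solution to the Ricci flow is controlled locally, for a definite time, by its initial values on a ball and an upper bound on the scalar curvature. The estimate holds in every dimension and involves neither the volume nor the injectivity radius. It implies that a solution of bounded scalar curvature cannot lose a uniform curvature bound instantaneously. With no bound at all on the solution, we prove the same estimate for a time proportional to the injectivity radius. Both time spans are optimal up to constants. We also prove that Shi's solution is the only complete solution emerging from a large class of collapsed metrics, including metrics with cusps that no covering can unwrap.
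\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g_0)$ be a complete connected Riemannian manifold of bounded curvature. By a theorem of Shi \cite{Shi}, the Ricci flow
\begin{equation}\label{eq:rf}
\frac{\partial}{\partial t}g=-2\Rc(g),\qquad g(0)=g_0,
\end{equation}
has a complete solution $\hat g(t)$ whose curvature is bounded on each compact subinterval of a maximal interval $[0,T_*)$. Chen and Zhu \cite{CZ} proved that it is the only solution with this property. To ask whether there are other complete solutions is therefore to ask whether the curvature of a complete solution can be bounded at one time and unbounded immediately afterwards. Throughout, a \emph{complete solution} is one which is smooth on $M\times[0,T]$ and complete at each time. No curvature bound is implied.

Kotschwar, Munteanu, and Wang \cite{KMW}, extending work of \v{S}e\v{s}um \cite{Sesum} and Kotschwar \cite{Kot}, showed that a bound on the Ricci tensor prevents both instantaneous and finite-time blow-up of the curvature. Their estimate is local and is insensitive to collapsing. The natural next step, which they discuss, is to put the scalar curvature in place of the Ricci tensor. For finite-time singularities on closed manifolds, recent preprints show that this is possible in dimension four \cite{OA2} and impossible in high dimensions \cite{OA1}.

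Instantaneous blow-up is known not to occur on surfaces \cite{Top2}, nor on three-manifolds of nonnegative sectional curvature \cite{Chen}. Huang and Peng \cite{HP1,HP2} have recently excluded it in all dimensions when the injectivity radius of $g_0$ has a positive lower bound. They do so by extending Perelman's pseudolocality theorem \cite{Per} to arbitrary complete solutions. Without such a lower bound, however, pseudolocality is false. In an example of Topping (see \cite{Lu}), curvature from the caps of a thin cylinder reaches its flat middle in an arbitrarily short time. The same mechanism produces his contracting cusps \cite{Top1}, in which curvature arrives from spatial infinity in no time at all.

Our main result is a local estimate which remains valid in the collapsed setting. We write $B_t(x,r)$ and $d_t$ for the balls and the distance of $g(t)$, and $R_+=\max\{R,0\}$ for the positive part of the scalar curvature.

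\begin{theorem}\label{thm:local}
There are constants $c$, $C>0$, depending only on $n$, with the following property. Let $(M^n,g(t))$ be a complete solution to the Ricci flow on $[0,T]$, where $T\le cr^2$, and suppose that
\[
|\Rm|(\cdot,0)\le r^{-2}\quad\text{on }B:=B_0(x_0,r).
\]
Assume that at least one of the following conditions holds:
\begin{enumerate}
\item[(i)] $\displaystyle\int_0^T\sqrt{R_+(x,t)}\,dt\le cr$ for every $x\in B$;
\item[(ii)] $T\le cr\,\inf_B\inj_{g(0)}$.
\end{enumerate}
Then $|\Rm|(x_0,t)\le Cr^{-2}$ for all $0\le t\le T$.
\end{theorem}

In particular, if $r=1$ and $R\le K$ on $B\times[0,T]$, the curvature at $x_0$ is controlled for a time $c/\sqrt{1+K}$, however collapsed $B$ may be. Unlike the estimate of \cite{KMW}, ours requires completeness and concerns a short time. By \cite{OA1}, the second restriction cannot be removed in general. Under (ii), nothing is assumed about the solution at positive times, and the time span is linear in the injectivity radius. Pseudolocality would give a quadratic one.

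Both conditions are optimal up to the value of $c$. For small $\iota>0$, consider the cigar soliton
\[
g(t)=\frac{\iota^2|dz|^2}{e^{4t/\iota^2}+|z|^2},\qquad R=\frac{4\iota^{-2}e^{4t/\iota^2}}{e^{4t/\iota^2}+|z|^2},
\]
or its product with $\mathbb{R}^{n-2}$, and take $|x_0|=e^{2/\iota}$ and $T=\iota$. On $B_0(x_0,1)$ we have $|\Rm|\le1$ and $\inj\ge\iota$ initially, and $\int_0^T\sqrt R\,dt\le2$. Yet $R(x_0,T)=2\iota^{-2}$.

Part (i) shows that, as far as instantaneous blow-up is concerned, the scalar curvature does replace the Ricci tensor in every dimension. In fact, it is enough to control the volume form at a single time.

\begin{corollary}\label{cor:scalar}
Let $g(t)$, $0\le t\le T$, be a complete solution to \eqref{eq:rf}, where $g_0$ has bounded curvature. Suppose that either
\[
\int_0^T\sup_M\sqrt{R_+(\cdot,t)}\,dt<\infty
\qquad\text{or}\qquad
\inf_M\frac{dv_{g(T)}}{dv_{g(0)}}>0.
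\]
Then $g(t)=\hat g(t)$ wherever both are defined. In particular, the curvature of $g(t)$ is uniformly bounded for a short time.
\end{corollary}

We next give conditions on $g_0$ alone under which no other complete solution exists. One of them is topological. Let $Z\subset M$ be open, let $N$ be a complete manifold of bounded curvature and positive injectivity radius, and let $\pi:Z\to N$ be a smooth map with bounded differential. If $\gamma$ is a sufficiently short loop in $Z$, then $\pi\circ\gamma$ lies in a small convex ball and can be contracted there. Every disc in $Z$ with boundary $\gamma$ thus determines a sphere in $N$. We say that $\pi$ \emph{detects} $\gamma$ if none of these spheres is null-homotopic. A geodesic loop will always be nonconstant, and may have a corner at its base point.

\begin{theorem}\label{thm:unique}
Let $(M^n,g_0)$ be complete with bounded curvature. Assume that at least one of the following conditions holds:
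\begin{enumerate}
\item[(a)] there is a function $0<\iota\le\min\{1,\inj_{g_0}\}$ such that $\log\iota$ is Lipschitz and the metric $\iota^2g_0$ is complete;
\item[(b)] for some small $a>0$, there is a map $\pi:Z\to N$ as above, with $Z$ containing the $a$-neighborhood of $\{\inj_{g_0}<a\}$, which detects every geodesic loop of length less than $a$.
\end{enumerate}
Then every complete solution to \eqref{eq:rf} agrees with $\hat g(t)$ wherever both are defined.
\end{theorem}

Condition (a) says, roughly, that $M$ has no cusp of finite area. It holds whenever $\inj_{g_0}\ge c/(1+d(x_0,\cdot))$. For example, every complete solution starting from a Ricci-flat metric of bounded curvature with this property is stationary.

Condition (b) places no restriction on the rate of collapse. It holds, with $N$ a point, if short geodesic loops are not contractible in $Z$, even though they may be contractible in $M$. By the covering homotopy theorem, it also holds if $\pi$ is the restriction of a fiber bundle over $N$ and each short geodesic loop is essential in the part of the bundle lying over a convex ball. As an example, take any metric on $\mathbb{R}^{2m}$, $m\ge2$, which outside a compact set has the form
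\[
ds^2+g_{\mathbb{CP}^{m-1}}+e^{-2s}\sigma^2,
\]
where $\sigma$ is the connection form of the Hopf fibration. This cusp is simply connected, but (b) holds with $N=\mathbb{CP}^{m-1}\times\mathbb{R}$.

We do not settle the uniqueness question for all metrics of bounded curvature. A counterexample would have to violate both conditions in Theorem \ref{thm:unique} and both conditions in Corollary \ref{cor:scalar}.

The proofs rest on one principle: the curvature stays bounded as long as short loops are not filled in. Suppose that $|\Rm|(\cdot,0)\le r^{-2}$ on $B_0(x_0,r)$. Fix a smooth function $\varphi_0:M\to[-1,1]$ with $\varphi_0(x_0)=1$, with $\varphi_0=-1$ outside $B_0(x_0,r/2)$, and with $r|\nabla\varphi_0|+r^2|\nabla^2\varphi_0|\le C(n)$. Let $\varphi$ be the bounded solution of the heat equation along the flow with initial value $\varphi_0$. We denote by $U=U(x_0,r)$ the component of the set $\{\varphi>-1/4\}\subset M\times[0,T]$ which contains $(x_0,0)$.

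\begin{proposition}\label{prop:loops}
For each $\kappa>0$ there are $\varepsilon$, $C>0$, depending only on $n$ and $\kappa$, with the following property. In the situation above, suppose that $T\le\varepsilon r^2$ and that no geodesic loop of $g(0)$ which lies in $U\cap\{t=0\}$ and has length less than $\kappa r$ is contractible in $U$. Then $|\Rm|(x_0,t)\le Cr^{-2}$ for all $0\le t\le T$.
\end{proposition}

When there are no short loops at all, this is a form of the pseudolocality theorem of \cite{HP2}. In general we work on the universal cover of $U$, where the solution is incomplete. We replace completeness by a singular potential in the conjugate heat equation. The rest of the argument follows Perelman \cite{Per} and uses the local entropy of Wang \cite{Wang}. The link with the scalar curvature is the pointwise inequality \eqref{eq:speed} below. It is a local form of an estimate of Bamler and Zhang \cite[Lemma 3.1]{BZ}, and a related quantity is used in \cite{HP1}.

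We prove Proposition \ref{prop:loops} in the next section. Section \ref{sec:local} contains the proofs of Theorem \ref{thm:local} and Corollary \ref{cor:scalar}, and Section \ref{sec:unique} that of Theorem \ref{thm:unique}.

\section{The main estimate}

In this section $g(t)$ is a complete solution on $M\times[0,T]$, and we rescale so that $r=1$ and assume $T\le1$. We write $\Box=\partial_t-\Delta$. The letters $c$ and $C$ denote positive constants depending only on $n$, unless stated otherwise. The letter $C_g$ denotes a finite constant which may depend on the solution.

\subsection{The heat equation}

We begin with a maximum principle of the kind used in \cite{Chen} and \cite{HP1}.

\begin{lemma}\label{lem:max}
\begin{enumerate}
\item[(a)] There is a smooth proper function $\zeta\ge0$ on $M\times[0,T]$ with $|\nabla\zeta|\le C_g$ and $\Box\zeta\ge-C_g$.
\item[(b)] Let $\psi\le1$ be smooth, with $|\nabla\psi|^2\le b$ and $\Box\psi\le b$. Let $w$ be continuous, with $\Box w\le-\beta w^2$ in the barrier sense wherever $w>0$, where $\beta>0$. If $A\ge 0$ and $w(\cdot,0)\le A$ wherever $\psi(\cdot,0)>0$, then $\psi^2w\le\max\{A,8b/\beta\}$ wherever $\psi>0$.
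\end{enumerate}
\end{lemma}

\begin{proof}
The metrics $g(t)$ converge to $g(t_0)$ uniformly on $\overline{B_{t_0}(x_0,2L)}$ as $t\to t_0$, so $B_t(x_0,L)\subset B_{t_0}(x_0,2L)$ for $t$ near $t_0$. Hence $d=d_t(x_0,x)$ is continuous and proper on $M\times[0,T]$. By \cite[Lemma 8.3]{Per}, $\Box d\ge-C_g$ on $\{d\ge1\}$ in the barrier sense. Composing $d$ with a smooth nondecreasing function that is constant on $[0,2]$ and linear at infinity, we obtain a function with the properties in (a), except for smoothness.

To smooth it, take at each point a smooth upper barrier which touches only there. Lower it slightly, so that it lies below the function near that point and above it near the boundary of its domain. A regularized minimum of a locally finite family of these barriers is smooth; this is Richberg's device, see \cite[Section I.5]{Dem}. It satisfies the same inequalities, since the regularized minimum is concave and its partial derivatives are nonnegative with sum one. This proves (a).

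For (b), we may replace $\psi$ by $\psi-\zeta/L$ and let $L\to\infty$, so we may assume that $\{\psi\ge0\}$ is compact. At a positive maximum of $\psi^2w$ with $t>0$, we have $\nabla w=-2w\nabla\psi/\psi$, and so
\[
0\le\Box(\psi^2w)=\psi^2\Box w+2w\psi\Box\psi+6w|\nabla\psi|^2\le w(8b-\beta\psi^2w).\qedhere
\]
\end{proof}

If $w$ is bounded above, $\Box w\le0$, and $w(\cdot,0)\le0$, then (b), applied to $e^{-t}w$ with $\psi=1$, gives $w\le0$. So bounded solutions of the heat equation are unique. The one with continuous initial value $f$ is given by $\int f\,d\nu_{x,t}$, where the heat kernel measure $\nu_{x,t}$ is a probability measure on $M$.

\begin{lemma}\label{lem:speed}
The function $\varphi$ satisfies $|\nabla\varphi|\le C$ everywhere, and
\begin{equation}\label{eq:speed}
|\partial_t\varphi|\le C\big(1+\sqrt{R_+}\big)\qquad\text{wherever }\varphi\ge-\tfrac12.
\end{equation}
\end{lemma}

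\begin{proof}
Along the Ricci flow we have
\[
\Box|\nabla\varphi|^2=-2|\nabla^2\varphi|^2,\qquad\Box\Delta\varphi=2\langle\Rc,\nabla^2\varphi\rangle,\qquad\Box R=2|\Rc|^2.
\]
Since $|\varphi|\le1$, the function $Q=(8+\varphi^2)|\nabla\varphi|^2$ satisfies
\[
\Box Q\le-2|\nabla\varphi|^4-16|\nabla^2\varphi|^2+8|\nabla^2\varphi||\nabla\varphi|^2\le-Q^2/81.
\]
By Lemma \ref{lem:max}, $|\nabla\varphi|\le C_0$ for some $C_0=C_0(n)$.

For a constant $a\in\mathbb{R}$, let $P=R+a\Delta\varphi+a^2(C_0^2-|\nabla\varphi|^2)$. Wherever $P<0$ we have $R+a\Delta\varphi\le P$, and hence
\[
\Box P=2|\Rc|^2+2a\langle\Rc,\nabla^2\varphi\rangle+2a^2|\nabla^2\varphi|^2\ge\frac{R^2+a^2(\Delta\varphi)^2}{n}\ge\frac{P^2}{2n}.
\]
Lemma \ref{lem:max}, with $w=-P$ and $\psi=(1+\varphi)/2$, gives $P\ge-C(1+|a|)$ on $\{\varphi\ge-1/2\}$. This holds for every $a$. So, at each point of that set,
\[
|a||\Delta\varphi|\le R+C(1+a^2)\qquad\text{for all }a.
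\]
Taking $|a|=1+\sqrt{R_+}$ gives \eqref{eq:speed}.
\end{proof}

\subsection{The entropy of the covering space}

Let $\tilde U$ be the universal cover of $U$. It need not be a product of a manifold and an interval, but it is locally one. The flow, the operator $\Box$, and the function $\varphi$ all lift to it. Let $\Omega_t(b)$ be the part of the time-$t$ slice of $\tilde U$ on which $\varphi>b$. For a probability density $p$ on a time slice, set
\[
\W(p,\tau)=\int\Big(\tau\big(4|\nabla\sqrt p|^2+Rp\big)-p\log p\Big)dv-\frac n2\log(4\pi\tau)-n.
\]
Let $\mu(\Omega,\tau)$ be the infimum of $\W(p,\tau)$ over those $p$ for which $\sqrt p$ is smooth, or equivalently Lipschitz, with compact support in $\Omega$.

\begin{proposition}\label{prop:entropy}
If $0\le t\le T$, $\tau>0$, and $t+\tau\le c$, then
\[
\mu\big(\Omega_t(\tfrac12),\tau\big)\ge\mu\big(\Omega_0(0),\tau+t\big)-C(\tau+t).
\]
\end{proposition}

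\begin{proof}
Fix a density $p$ with $\sqrt p\in C_c^\infty(\Omega_t(1/2))$. We use $s\in[0,t]$ as the time variable and put $\sigma=\tau+t-s$.

We first replace $\varphi$ by a function with compact superlevel sets. For $L>0$, the set $U\cap\{\varphi\ge\zeta/L\}$ is compact. Lift a complete Riemannian metric from $U$ to $\tilde U$, and mollify its distance function from a point with a kernel lifted from $U$. The result is a smooth proper function $\xi\ge0$ on $\tilde U$ whose first two derivatives are bounded over each compact subset of $U$. Choose $L$ and then $L'$ large, and let
\[
\psi=\varphi-\zeta/L-\xi/L',\qquad\mathcal O=\{\psi>0,\ s\le t\}\subset\tilde U.
\]
Then $\mathcal O$ has compact closure, $\psi>1/2$ on the support of $p$, and
\[
\psi\le\varphi\le1,\qquad|\nabla\psi|\le C,\qquad\Box\psi\le1\qquad\text{on }\mathcal O.
\]

Let $V$ and $\Theta$ be smooth nonincreasing functions of $\psi$ which vanish for $\psi\ge1/8$ and equal $\psi^{-4}$ and $\psi^{-2}$, respectively, for $\psi\le1/16$. Let $k$ be a nondecreasing function of $\psi$, with smooth square root, which vanishes for $\psi\le1/8$ and equals $1$ for $\psi\ge1/2$. The chain rule gives
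\begin{equation}\label{eq:barriers}
\sigma\Box V-2V\ge-C\psi^{-6},\qquad(\Box+V)\Theta\ge\tfrac12\psi^{-6}-C,\qquad(\Box+V)k\le C.
\end{equation}

Let $h$ be the minimal nonnegative solution on $\mathcal O$ of
\[
(\Box+V)h=0,\qquad h|_{s=0}=k.
\]
By the maximum principle, $k-Cs\le h\le1$. In particular, $h\ge1-Ct\ge1/2$ on the support of $p$. Let $u$ be the minimal nonnegative solution on $\mathcal O$ of
\[
\partial_su=-\Delta u+(R+V)u,\qquad u|_{s=t}=p/h.
\]

Both functions decay rapidly as $\psi\to0$. Indeed, the geometry is bounded on the closure of $\mathcal O$ and $V=\psi^{-4}$ for small $\psi$. So, for small $b>0$ and large $K$, both depending on the solution, $e^{Ks-b/\psi}$ and $e^{-Ks-b/\psi}$ are supersolutions of the respective equations. Interior estimates on parabolic balls of radius comparable to $\psi^2$ then show that $h$, $u$, and their derivatives vanish faster than any power of $\psi$. The same is true of $|\nabla u|^2/u$, since a nonnegative function satisfies
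\[
\frac{|\nabla u|^2}{u}\le C_g\big(\rho^{-2}\sup u+\sup|\nabla^2u|\big),
\]
where the suprema are taken over a ball of small radius $\rho$. This justifies the integrations by parts below.

For a function $\chi$ of at most polynomial growth in $1/\psi$, together with its derivatives, we have $\frac{d}{ds}\int\chi u=\int u\,(\Box+V)\chi$. Taking $\chi=h$ and $\chi=1$, we obtain
\begin{equation}\label{eq:mass}
\int uh=1,\qquad\int u\le1+Ct
\end{equation}
at all times. Taking $\chi=\Theta$, which vanishes on the support of $p$, and using \eqref{eq:barriers}, we obtain
\begin{equation}\label{eq:moment}
\int_0^t\!\!\int\psi^{-6}u\le Ct.
\end{equation}

Where $u>0$, write $u=(4\pi\sigma)^{-n/2}e^{-f}$ and define
\[
v=\big(\sigma(2\Delta f-|\nabla f|^2+R+V)+f-n\big)u.
\]
We have $\partial_sf=-\Delta f+|\nabla f|^2-R-V+n/(2\sigma)$. Apply the operator $\partial_s+\Delta-2\nabla f\cdot\nabla$ to $v/u$, and compare with Perelman's computation \cite[Proposition 9.1]{Per}, which is the case $V=0$. The term $-V$ in $\partial_sf$ contributes
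\[
\sigma(-2\Delta V+2\langle\nabla f,\nabla V\rangle)-V,
\]
and the term $\sigma V$ in $v/u$ contributes
\[
\sigma(\partial_sV+\Delta V-2\langle\nabla f,\nabla V\rangle)-V.
\]
The terms involving $\nabla f$ cancel, and so
\begin{equation}\label{eq:v}
(\partial_s+\Delta-R-V)v=\Big(2\sigma\Big|\Rc+\nabla^2f-\frac{g}{2\sigma}\Big|^2+\sigma\Box V-2V\Big)u\ge-C\psi^{-6}u.
\end{equation}
The inequality also holds in the weak sense across the zero set of $u$, if we write $v$ in terms of $u$ and set $|\nabla u|^2/u=0$ there. To see this, work on a small cylinder, add to $u$ a small multiple of a positive solution, and use dominated convergence.

Pairing \eqref{eq:v} with $h$ and using \eqref{eq:moment}, we get
\begin{equation}\label{eq:mono}
\int vh\,\Big|_{s=0}\le\int vh\,\Big|_{s=t}+Ct.
\end{equation}
At both end times, an integration by parts gives
\[
\int vh=\W(uh,\sigma)+\int\Big(\sigma Vh-\sigma\frac{|\nabla h|^2}{h}+h\log h\Big)u.
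\]
At $s=t$, the last integral is nonpositive, because $Vu=0$ and $h\le1$. Thus $\int vh\le\W(p,\tau)$ at that time. At $s=0$, we have $h=k$, so $|\nabla h|^2/h\le C$ and $h\log h\ge h-1$. By \eqref{eq:mass}, the last integral is then at least $-C(\tau+t)$. Moreover, $uk$ is a probability density with compact support in $\Omega_0(0)$ and Lipschitz square root. The proposition now follows from \eqref{eq:mono}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:loops}}

Here the constants may depend also on $\kappa$. Geodesic loops of length less than $\kappa$ do not lift to closed curves in $\tilde U$. Hence each point of $\Omega_0(0)$ is the center of a relatively compact ball of definite size on which $|\Rm|\le1$ and the injectivity radius is bounded below. On a ball of small radius $\rho$ about such a point, the isoperimetric constant is within $C\rho^2$ of the Euclidean one. The entropy of that ball is therefore at least $-C\rho^2-C\tau$, by \cite[Lemma 3.5]{Wang}.

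Now use a partition of unity $\sum\chi_j^2=1$ subordinate to such balls, with $\sum|\nabla\chi_j|^2\le C\rho^{-2}$. By the convexity of $x\log x$, we obtain $\mu(\Omega_0(0),\tau)\ge-C\rho^2-C\tau\rho^{-2}$; this step is also in \cite{HP1}. Taking $\rho=\tau^{1/4}$ and applying Proposition \ref{prop:entropy}, we find that, for small $T$,
\begin{equation}\label{eq:small}
\mu\big(\Omega_t(\tfrac12),\tau\big)\ge-C\sqrt T\qquad\text{for }0\le t\le T,\ 0<\tau\le T.
\end{equation}

We claim that, if $T\le\varepsilon(n,\kappa)$, then
\begin{equation}\label{eq:Ct}
|\Rm|\le C/t\qquad\text{on }U\cap\{\varphi\ge\tfrac58\}.
\end{equation}
Let $\omega=\varphi-\frac12-d_t(x_0,\cdot)/L$, where $L$ is large depending on the solution. Let $A$ be the maximum of
\[
|\Rm|^{1/2}\min\{\sqrt t,\omega\}
\]
on the compact set $U\cap\{\omega\ge0\}$. It suffices to bound $A$ in terms of $n$ and $\kappa$, since we may then let $L\to\infty$. If there were no such bound, we would have a sequence of solutions with $T\to0$ and $A\to\infty$.

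Let the maximum be attained at $(\bar x,\bar t)$, and write $Q=|\Rm|(\bar x,\bar t)$ and $\bar\omega=\omega(\bar x,\bar t)$. Then $Q\bar t\ge A^2$ and $\bar\omega\sqrt Q\ge A$, and
\[
|\Rm|\le4Q\qquad\text{on }U\cap\{t\ge\bar t/4,\ \omega\ge\bar\omega/2\}.
\]
Since $|\nabla\omega|\le C$, this bound holds on the ball of radius $Q^{-1/2}$ about any point of $U$ with $t\ge\bar t/4$ and $\omega\ge3\bar\omega/4$. At such a point, \eqref{eq:speed} and \cite[Lemma 8.3(b)]{Per} give
\[
\partial_t\omega\le C\sqrt Q+L^{-1}\big(C_g+C\sqrt Q\big)\le C\sqrt Q.
\]
Following points backward in time, we conclude that
\[
B_{\bar t}\big(\bar x,cAQ^{-1/2}\big)\times\big[\bar t-cAQ^{-1},\bar t\,\big]\subset U\cap\{t\ge\bar t/4,\ \omega\ge\bar\omega/2\}.
\]

Lift this region to $\tilde U$ and rescale it by $Q$. By \eqref{eq:small} and the argument of \cite[Section 4]{Per}, the rescaled solutions are noncollapsed. By Hamilton's compactness theorem \cite{Ham}, a subsequence converges to a complete nonflat solution of bounded curvature on $(-\infty,0]$. Since $QT\to\infty$, it also follows from \eqref{eq:small} that every time slice of the limit has $\mu\ge0$ at every scale.

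On the other hand, the $\W$-entropy of a conjugate heat kernel based at time $0$ is nonpositive \cite{Per,CTY}. It therefore vanishes identically, and the limit is a shrinking soliton with singular time $0$. As its curvature is bounded up to that time, it is flat. This contradiction proves \eqref{eq:Ct}.

By \eqref{eq:Ct} and \eqref{eq:speed}, we have $|\partial_t\varphi(x_0,t)|\le C/\sqrt t$ as long as $\varphi(x_0,t)\ge5/8$. After decreasing $\varepsilon$, we thus have $\varphi(x_0,t)\ge7/8$ on $[0,T]$. The gradient bound for $\varphi$ then shows that $|\Rm|\le C/t$ on $B_t(x_0,c)$.

We finish with Chen's local estimate \cite[Theorem 3.1]{Chen}. It states that, if the balls $B_t(x_0,\rho)$ are relatively compact, with $|\Rm|\le\rho^{-2}$ on $B_0(x_0,\rho)$ at time zero and $|\Rm|\le K/t$ on $B_t(x_0,\rho)$, then $|\Rm|(x_0,t)\le C(n,K)\rho^{-2}$. This completes the proof of Proposition \ref{prop:loops}. \qed

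\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

\subsection{Bounded scalar curvature}

We need one fact from the collapsing theory of Cheeger, Fukaya, and Gromov.

\begin{lemma}\label{lem:cfg}
There are $\rho$, $\kappa\in(0,1)$, depending only on $n$, with the following property. If $B(x,1)$ is a relatively compact ball on which $|\Rm|\le1$, then no geodesic loop in $B(x,\rho/2)$ of length less than $\kappa$ is contractible in $B(x,\rho)$.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be a cutoff function supported in $B(x,1/2)$ and equal to $1$ on $B(x,1/4)$, with $|\nabla\chi|+|\nabla^2\chi|\le C$. The metric $\chi^{-2}g$ is complete on $\{\chi>0\}$ and has curvature bounded by $C$. So we may assume that the manifold is complete with bounded curvature.

By \cite[Theorem 1.7]{CFG}, there is then a uniformly equivalent metric for which some open set containing $B(x,\rho)$ has a covering space with injectivity radius bounded below, where $\rho=\rho(n)$. Balls in this cover therefore have a definite volume for the original metric as well. By \cite{CGT}, the injectivity radius of the original metric on the cover is bounded below over $B(x,\rho/2)$. So short geodesic loops there do not lift to closed curves.
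\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local} under condition (i)]
We may assume $r=1$. Take $\rho$ and $\kappa$ from Lemma \ref{lem:cfg}, and let $\varphi$ and $U=U(x_0,\rho)$ be associated with the ball $B_0(x_0,\rho)$.

If $d_0(x_0,y)=3\rho/4$, then $\varphi(y,0)=-1$. For $\varphi(y,\cdot)$ to reach the value $-1/4$, it must cross the interval $[-1/2,-1/4]$. By the rescaled form of \eqref{eq:speed}, this requires
\[
\frac14\le C\int_0^T\Big(\rho^{-2}+\rho^{-1}\sqrt{R_+(y,t)}\Big)dt,
\]
which is impossible if $c$ is small. Since $U$ is connected, it follows that
\[
U\subset B_0(x_0,\rho)\times[0,T].
\]

A loop at time zero which is contractible in $U$ is therefore contractible in $B_0(x_0,\rho)$. As $U\cap\{t=0\}\subset B_0(x_0,\rho/2)$, Lemma \ref{lem:cfg} verifies the hypothesis of Proposition \ref{prop:loops}, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scalar}]
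By \cite[Corollary 2.3]{Chen}, $R$ is bounded below on $M\times[0,T]$. Since $\log(dv_{g(0)}/dv_{g(T)})=\int_0^TR\,dt$, the second hypothesis gives a uniform bound on $\int_0^TR_+\,dt$. Under either hypothesis, then, $\int_t^{t+s}\sqrt{R_+}$ tends to zero with $s$, uniformly on $M$.

Let $t_1$ be the supremum of the times up to which $g=\hat g$, and suppose that $t_1<\min\{T,T_*\}$. Then $g(t_1)=\hat g(t_1)$ has bounded curvature. Applying part (i) of Theorem \ref{thm:local} at every point, we bound the curvature of $g(t)$ uniformly for a short time after $t_1$. By \cite{CZ}, the two solutions agree on this longer interval, a contradiction.
\end{proof}

\subsection{The speed of propagation}

To prove part (ii), we show that curvature travels at a speed of at most $C/\inj$. The first step is a regularity statement in the spirit of \cite{Simon}.

\begin{lemma}\label{lem:close}
There is $\eta=\eta(n)\in(0,1/2)$ with the following property. Suppose that $d\le\eta$, that $|\Rm|(\cdot,0)\le1$ on $B_0(x,d)$, and that
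\begin{equation}\label{eq:close}
e^{-\eta}g(0)\le g(t)\le e^{\eta}g(0)
\end{equation}
on $B_0(x,d)\times[0,s]$. Then $|\Rm|(x,s)\le Cd^{-2}$.
\end{lemma}

\begin{proof}
Pull the solution back by the exponential map of $g(0)$ at $x$. For small $\eta$, we obtain a solution on the Euclidean ball $\{|y|<d\}$ which lies between $e^{-2\eta}$ and $e^{2\eta}$ times the Euclidean metric. We claim that
\[
|\Rm|^{1/2}\min\{\sqrt t,\,d/2-|y|\}\le C.
\]

If not, rescaling a sequence of counterexamples at the maximum points of this quantity produces a complete nonflat ancient solution of bounded curvature. This limit has $R\ge0$, and each of its time slices satisfies the Euclidean isoperimetric inequality up to a factor $1-C\eta$. For small $\eta$, the pseudolocality theorem \cite{Per,CTY} applies to it at arbitrarily large scales and from arbitrarily early times. So the limit is flat, a contradiction.

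The claim proves the lemma when $s\ge d^2$. When $s\le d^2$, we combine it with Chen's local estimate, stated at the end of the preceding section.
\end{proof}

\begin{proposition}\label{prop:front}
There is $c_0=c_0(n)>0$ with the following property. Let $g(t)$ be a complete solution on $[0,T]$, and let $\theta:M\to[0,c_0]$ be continuous with compact support. Suppose that $|\Rm|(\cdot,0)\le1$ on the unit neighborhood of this support, and that
\begin{equation}\label{eq:theta}
\theta(y)\ge\theta(x)-c_0\min\{1,\inj_{g(0)}(x)\}\,d_0(x,y)\qquad\text{whenever }d_0(x,y)\le1.
\end{equation}
Then \eqref{eq:close} holds at every point $(x,t)$ with $t\le\theta(x)$.
\end{proposition}

\begin{proof}
Suppose not. By compactness, there is a point $(x,t)$ with $0<t\le\theta(x)$ at which \eqref{eq:close} fails to be strict, and for which $t$ is as small as possible. Write $\iota=\min\{1,\inj_{g(0)}(x)\}$, and for $s<t$ put
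\[
d(s)=\min\Big\{\eta,\ \frac{t-s}{c_0\iota}\Big\}.
\]
By \eqref{eq:theta}, we have $\theta>s$ on $B_0(x,d(s))$. So \eqref{eq:close} holds on that ball up to time $s$, and Lemma \ref{lem:close} gives
\begin{equation}\label{eq:cone}
|\Rm|(\cdot,s)\le Cd(s)^{-2}\qquad\text{on }B_0\big(x,d(s)/2\big).
\end{equation}

Let $\varepsilon>0$ be a small constant to be chosen, assume $c_0\le\varepsilon$, and set $s_1=\max\{0,t-\varepsilon\iota^2\}$. If $s_1>0$, then $d(s_1)\ge\eta\iota$. So, whether or not $s_1$ is positive, the metric $g(s_1)$ satisfies \eqref{eq:close} and $|\Rm|\le C\iota^{-2}$ on $B_0(x,\eta\iota/2)$. Since $\inj_{g(0)}(x)\ge\iota$, this ball has volume at least $c\iota^n$. By \cite{CGT}, the injectivity radius of $g(s_1)$ is at least $c\iota$ on $B_0(x,\eta\iota/4)$. These constants do not depend on $\varepsilon$ or $c_0$.

We now apply Proposition \ref{prop:loops} from time $s_1$, at a scale comparable to $\iota$, where there are no short geodesic loops. If $\varepsilon\le\varepsilon(n)$, it gives $|\Rm|(x,s)\le C\iota^{-2}$ for $s_1\le s\le t$. Together with \eqref{eq:cone}, this yields
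\[
\int_0^t|\Rm|(x,s)\,ds\le Ct+C\int_{\varepsilon\iota^2}^\infty\frac{c_0^2\iota^2}{\sigma^2}\,d\sigma+C\varepsilon\le C\Big(c_0+\frac{c_0^2}{\varepsilon}+\varepsilon\Big).
\]
Choosing first $\varepsilon$ and then $c_0$ small, we find that $2\int_0^t|\Rc|(x,s)\,ds<\eta$. Thus \eqref{eq:close} is strict at $(x,t)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local} under condition (ii)]
Rescale so that $r=4$, and let $\iota=\min\{1,\inf_B\inj_{g(0)}\}$. The function
\[
\theta=\tfrac12c_0\iota\,\big(2-d_0(x_0,\cdot)\big)_+
\]
satisfies the hypotheses of Proposition \ref{prop:front}. Hence \eqref{eq:close} holds on $B_0(x_0,1)$ for $t\le c_0\iota/2$. If $c$ is small, this covers all of $[0,T]$, and Lemma \ref{lem:close} gives the estimate.
\end{proof}

\section{On the uniqueness of Shi's solution}\label{sec:unique}

We now prove Theorem \ref{thm:unique}. Conditions (a) and (b) are preserved, after changing constants, when $g_0$ is replaced by a uniformly equivalent metric of bounded curvature. Indeed, by \cite{CGT}, the two injectivity radii, truncated at $1$, are comparable. Moreover, a short geodesic loop of either metric is homotopic through short loops to a geodesic loop of the other, as one sees by lifting it under the exponential map. The latter loop is nonconstant, because a short geodesic loop cannot be contracted through short loops when the curvature is bounded.

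In particular, the conditions hold for each $\hat g(t)$ with $t<T_*$. As in the proof of Corollary \ref{cor:scalar}, it is therefore enough to show that any complete solution $g(t)$ to \eqref{eq:rf} has uniformly bounded curvature for a short time. We may assume that $|\Rm|(\cdot,0)\le1$.

\begin{proof}[Proof of Theorem \ref{thm:unique} under condition (a)]
Let $\delta$ be the distance from a fixed point in the complete metric $\iota^2g_0$. If $\Lambda$ is the Lipschitz constant of $\log\iota$, then
\[
|\delta(x)-\delta(y)|\le e^{\Lambda}\iota(x)\,d_0(x,y)\qquad\text{whenever }d_0(x,y)\le1.
\]
So Proposition \ref{prop:front} applies to each of the compactly supported functions
\[
\theta_j=c_0e^{-\Lambda}\min\{1,(j-\delta)_+\}.
\]
Letting $j\to\infty$, we see that \eqref{eq:close} holds on all of $M$ for $t\le c_0e^{-\Lambda}$. Lemma \ref{lem:close} then bounds the curvature.
\end{proof}

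For (b), we use the heat kernel to locate each point of space-time in the initial manifold. Given $0<r<1$, call $z\in M$ a \emph{center} of $(x,t)$ if
\[
\nu_{x,t}\big(B_0(z,r)\big)>\tfrac9{10}.
\]
Any two centers of the same point are within distance $2r$ of each other. For fixed $z$, the set of points with center $z$ is open in $M\times[0,T]$, since $\nu_{x,t}(B_0(z,r))$ is a supremum of continuous solutions of the heat equation.

\begin{lemma}\label{lem:center}
If $t\le cr^2$, then $(x,t)$ has a center.
\end{lemma}

\begin{proof}
Bamler \cite[Theorem 3.5]{Bam} showed that $(\partial_t-\Delta_x-\Delta_y)d_t^2(x,y)\ge-C$ in the barrier sense. The proof uses only the second variation along a minimizing geodesic, so it applies to any complete solution. The same inequality then holds for $\min\{d_t^2,1\}$. The maximum principle for bounded functions, applied on the complete solution $M\times M$ and evaluated on the diagonal, gives
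\[
\iint\min\{d_0^2(y,z),1\}\,d\nu_{x,t}(y)\,d\nu_{x,t}(z)\le Ct.
\]
Hence $\nu_{x,t}(M\setminus B_0(z,r))\le Ct/r^2$ for some $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique} under condition (b)]
Let $Z_0=\{\inj_{g_0}<a\}$ and $L=\sup|d\pi|$. Fix $r<\min\{a,1\}/10$ so small that balls of radius $10Lr$ in $N$ are convex and admit centers of mass. In what follows, we decrease $T$ finitely many times, by amounts depending only on $n$, $a$, and $r$.

By \cite{CGT}, the injectivity radius is bounded below on the $2$-neighborhood of $M\setminus Z_0$. By part (ii) of Theorem \ref{thm:local}, the curvature is then uniformly bounded on the unit neighborhood of $M\setminus Z_0$ for $0\le t\le T$. It remains to estimate it at points $x_0$ with $B_0(x_0,1)\subset Z_0$.

We first claim that every center of a point of $Z_0\times[0,T]$ lies within distance $3r$ of $Z_0$. Let $y\in\partial Z_0$, and let $\varphi^y$ be the solution of the heat equation associated with the ball $B_0(y,r)$. Since $R(y,\cdot)$ is bounded, \eqref{eq:speed} gives $\varphi^y(y,t)\ge1/2$ on $[0,T]$. It follows that
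\[
\nu_{y,t}\big(M\setminus B_0(y,r/2)\big)\le\tfrac14.
\]
Choose a continuous function $0\le f\le1$ which vanishes on the $r$-neighborhood of $Z_0$ and equals $1$ outside its $2r$-neighborhood. The solution $F(x,t)=\int f\,d\nu_{x,t}$ vanishes initially on $Z_0$ and is at most $1/4$ on $\partial Z_0\times[0,T]$. The maximum principle, applied to $(F-1/4)_+$ extended by zero outside $Z_0$, shows that $F\le1/4$ on $Z_0\times[0,T]$. This proves the claim.

In particular, these centers lie in $Z$, and so do the minimizing geodesics between any two centers of the same point. By Lemma \ref{lem:center}, the open sets of points with a given center $z$ cover $Z_0\times[0,T]$. Choose a subordinate partition of unity $\{\chi_z\}$, and let $\Phi(x,t)$ be the center of mass of the points $\pi(z)$ with the weights $\chi_z(x,t)$. This defines a continuous map
\[
\Phi:Z_0\times[0,T]\to N.
\]
Since $\nu_{x,0}$ is the point mass at $x$, we have $d(\Phi(x,0),\pi(x))\le Lr$. So $\Phi(\cdot,0)$ is homotopic to $\pi$ along short geodesics.

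Now let $B_0(x_0,1)\subset Z_0$, and let $\varphi$ and $U=U(x_0,r)$ be associated with $B_0(x_0,r)$. The scalar curvature is bounded on $\partial Z_0\times[0,T]$, so \eqref{eq:speed} shows that $\varphi<-1/4$ there. Hence $U\subset Z_0\times[0,T]$. At a point $(x,t)\in U$ we have
\[
-\tfrac14<\varphi(x,t)\le-1+2\nu_{x,t}\big(B_0(x_0,r/2)\big).
\]
So every center of $(x,t)$ lies in $B_0(x_0,2r)$. Consequently, $\Phi(U)$ is contained in the convex ball $B'$ of radius $3Lr$ about $\pi(x_0)$.

Suppose that a geodesic loop $\gamma\subset U\cap\{t=0\}$ of length less than $r$ bounds a disc in $U$. Write this disc as $q\mapsto(D(q),t(q))$. Then $D$ is a disc in $Z_0$ with boundary $\gamma$. The maps
\[
q\mapsto\Phi\big(D(q),\lambda t(q)\big),\qquad0\le\lambda\le1,
\]
deform $\Phi(D(\cdot),0)$, with fixed boundary, to a disc in $B'$. The discs $\pi\circ D$ and $\Phi(D(\cdot),0)$ are homotopic through discs whose boundaries stay in $B'$. Therefore the sphere in $N$ determined by $D$ is null-homotopic. This contradicts the assumption that $\pi$ detects $\gamma$.

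Proposition \ref{prop:loops} thus applies with $\kappa=1$, and gives $|\Rm|(x_0,t)\le Cr^{-2}$ for $0\le t\le T$. Neither $r$ nor $T$ depends on $x_0$, so the proof is complete.
\end{proof}

\end{document}
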